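# Normal numbers with discrepancy below Levin's bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $b\ge2$ we construct a real number $x$ such that the first $N$ terms of $(b^jx \bmod 1)$ have discrepancy $O\big((\log N)^{3/2}(\log\log N)^2/N\big)$. The best previous bound was Levin's $O((\log N)^2/N)$ from 1999, and it was open whether that order is optimal.

## 1. Introduction

For an integer $b\ge 2$ put
$$D_N(x,b)=\sup_{J}\Big|\frac1N\#\{0\le j<N:\{b^jx\}\in J\}-|J|\Big|,$$
where $J$ runs over the subintervals of $[0,1)$. The number $x$ is normal in base $b$ exactly when $D_N(x,b)\to0$. The problem of how fast this can happen goes back to Korobov [6], who achieved $ND_N=O(N^{1/2})$. The best known results are as follows.

* For every $x$, $ND_N\ge c\log N$ infinitely often (Schmidt [10]).
* For every $b$ there is an $x$ with $ND_N=O((\log N)^2)$ (Levin [7]). Becher and Carton [3] and Hofer and Larcher [5] obtained the same bound for larger classes of numbers.
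* For Levin's number the order $(\log N)^2$ is exact, in base 2 and in every prime base (Hofer and Larcher [4, 5]).

Hofer and Larcher ask in [4] whether the least possible order of $ND_N$ is $\log N$, $(\log N)^2$, or something in between. In [5] they note that their results support the hypothesis that $(\log N)^2$ is best possible. The problem is also recorded as open in [1] and [8]. We show that this hypothesis fails in every base.

**Theorem 1.** *For every integer $b\ge2$ there is a computable real number $x$ with*
$$N\,D_N(x,b)=O_b\big((\log N)^{3/2}(\log\log N)^2\big).$$

The exact optimal order remains open.

**Method.** The guiding idea comes from Aistleitner, Hauke and Zafeiropoulos [2], who construct a sequence that has exponential gaps but is not equidistributed. They deliberately create many identical pieces, in their case gaps of equal length. Exchanging these pieces preserves the local statistics, and the exchanges are used to steer the global distribution.

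We use this principle to improve the distribution. We repeat blocks of digits so that, at every large scale, stretches of equal length can be exchanged without changing the multiset of short subwords (Section 6). We then choose the exchanges so that errors cancel (Section 5), using an exponential potential as in Spencer's balancing games [11].

This controls a limited family of test intervals. All others are handled by randomizing Levin's Pascal-matrix construction (Sections 2–4), in the spirit of scrambled nets [9]. The only outside results used are standard inequalities, including those of Hoeffding and Azuma.

## 2. Set-up

Implied constants depend only on $b$. Intervals of positions consist of integers, and $w[i,j)$ is the restriction of $w$ to $[i,j)$.

Let $q=b^4$. *Digits* are elements of $\{0,\dots,q-1\}$. Let $R=\prod_\alpha F_\alpha$ be the product of the finite fields whose orders are the maximal prime powers dividing $q$. Then $|R|=q$ and $|F_\alpha|\ge16$. Let $k$ be a large power of 4, and put
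$$K=10k,\qquad Z=\sqrt k,\qquad L=\log_2k,\qquad n=5L^2 .$$
A *scale* is a power of two $p$ with $L^2\le p\le Z$.

A *threshold* is a number $t=\sum_{0\le j<k}t_jq^{-j-1}$, identified with its digit sequence padded by zeros. Deleting its first $h$ digits gives the threshold $t^{(h)}=\{q^ht\}$. Digit sequences are compared lexicographically.

**Proposition 2.** *There is a digit word $\Omega_k$ of length $(q+2)Kq^k$ such that, for every digit sequence $\omega$ beginning with $\Omega_k$, every $N\le|\Omega_k|$ and every threshold $t$,*
$$\big|\#\{j<N:\omega[j,\infty)<t\}-Nt\big|\ll L^2k^{3/2}.$$

*Proof of Theorem 1.* Let $x$ have base-$q$ expansion $\Omega_{k_0}\Omega_{4k_0}\Omega_{16k_0}\cdots$. On $\Omega_k$, rounding an endpoint to a multiple of $q^{-k}$ costs $O(k)$. If the $N$th digit lies in $\Omega_k$, then $k\ll\log N$. Summing over the stages proves the bound in base $q$.

The sequence $\{b^jx\}$ interleaves the images of $\{q^jx\}$ under multiplication by $1,b,b^2,b^3$. The preimage of an interval under each of these maps consists of $O(1)$ intervals, so the bound holds in base $b$. Finally, a word $\Omega_k$ minimizing the largest error can be found by finite search. ∎

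### Rows and nodes

The *coefficients* are units $a_r(i)\in R^\times$, for $0\le r<k$ and $i\in\mathbb Z$. We call $a_r$ *layer $r$*. For $w\in R^{\mathbb Z}$ define
$$\nabla w(i)=w(i+1)-w(i),\qquad \partial_rw=\nabla(a_rw),\qquad T_r=\partial_{r-1}\cdots\partial_0,\qquad V_r=\ker T_r .$$
These operators also act on finite words, each $\partial_r$ shortening the word by one. The value $T_rw(i)$ is a linear form in $w(i),\dots,w(i+r)$ whose first and last coefficients are units. So an element of $V_r$ can be prescribed arbitrarily on any $r$ consecutive positions, and is then unique.

The coefficients are *admissible* if all layers and all elements of $V_k$ are $K$-periodic. Assume this for now. Fix also bijections $\psi_j$ from $R$ to the digits, $K$-periodic in $j$.

A *row* is an element $u\in V_k$. Its digits are $\psi_j(u(j))$, $j\ge0$. A *node of level $r$* is a coset $\nu_r(u)=u+V_r$, and its *word* is $T_ru$. The nodes form a $q$-ary tree under inclusion. The children of $\nu_{r+1}(u)$ have the words
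$$T_ru+c/a_r\qquad(c\in R).\tag{1}$$

Let $u^*$ be the row whose first $k$ digits are $10\cdots0$. The *coordinates* of $u$ are $m_r(u)=T_r(u-u^*)(0)$, for $r<k$. The first $j$ coordinates and the first $j$ digits determine each other. A node of level $r$ is obtained by fixing $m_r,\dots,m_{k-1}$.

Number the elements of $R$ by $0,\dots,q-1$, with zero first. Let $\pi$ be the permutation of rows that adds 1 modulo $q^Z$ to $\sum_{r<Z}m_rq^r$ and keeps the other coordinates. For each $j\le k$, it induces a permutation of the possible first $j$ digits.

Let $\langle u,v\rangle$ be the first $K$ digits of $u$ followed by the digits of $v$. For $0\le i<K$ and a set $U$ of rows, put
$$\Delta_i(U;t)=\sum_{u\in U}\Big(\mathbf 1\big[\langle u,\pi u\rangle[i,\infty)<t\big]-t\Big),\qquad \Delta(U;t)=\sum_{i<K}\Delta_i(U;t).$$

**Lemma 3.** *Let $\nu$ be a node of level $r$ and $0\le i<K$. Then $u\mapsto\langle u,\pi u\rangle[i,i+r)$ is a bijection from $\nu$ to the digit words of length $r$. If $v\in\nu$ is the row sent to $t[0,r)$, then*
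$$\Delta_i(\nu;t)=\mathbf 1\big[\langle v,\pi v\rangle[i+r,\infty)<t^{(r)}\big]-t^{(r)}.$$
*In particular $|\Delta(\nu;t)|\le K$, and $\Delta(\nu;t)=0$ if $t^{(r)}=0$.*

*Proof.* By periodicity, the first claim holds with $\langle u,u\rangle$ in place of $\langle u,\pi u\rangle$. Replacing the second $u$ by $\pi u$ applies a bijection to the part of the window at positions $\ge K$. The formula follows by counting the words smaller than $t[0,r)$. ∎

### A local formula

Fix a scale $p$, and let $\omega\ne10^{p-1}$ be a digit word of length $p$. If $\pi v$ begins with $\omega$, the carry in $\pi$ stops within the first $p$ coordinates. So $\pi v-v$ is an element of $V_p$ depending only on $\omega$. Let $g_\omega$ be this element multiplied by $\mathbf 1_{[K,\infty)}$. Put $g_\omega=0$ for $\omega=10^{p-1}$.

By periodicity, $g_\omega$ can be computed starting at position $K$: convert $\omega$ to coordinates, subtract 1, convert back, and extend the difference by the recurrence defining $V_p$. This recipe defines $g_\omega$ for arbitrary coefficients too, with the following property.

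**(G)** For $m\ge p$, the word $g_\omega[K,K+m)$ is determined by $\omega$ and the layers below $p$ on $[K,K+m)$. Also, $T_pg_\omega$ vanishes outside $[K-p,K)$.

For a threshold $t$ and $0\le i<K$, define
$$x_i(j)=\psi_j^{-1}(t_{j-i})-g_\omega(j)\quad(j\ge i),\qquad\text{where }\omega=t[K-i,K-i+p).$$
Call $i$ *regular at level $r$* if $K-i\ge r+L$, or if $K-i\le r-p$ and $\omega\ne10^{p-1}$. Occurrences of $10^{p-1}$ in $t$ cannot overlap. So only $O(p+k/p)=O(k/p)$ indices are irregular at each level.

Given $i$ and $r$, define $\Lambda:R^L\to R^L$ by applying $T_r$ to the word $0^r\varepsilon$ placed on $[i,i+r+L)$. This map is triangular and invertible. For a word $w$, put
$$e=(w-T_rx_i)[i,i+L),\qquad y_l=\psi_{i+r+l}\big(\psi_{i+r+l}^{-1}(t_{r+l})+(\Lambda^{-1}e)_l\big)\quad(0\le l<L),$$
$$Y^-_{i,r}(w)=\mathbf 1\big[y<t[r,r+L)\big]-t^{(r)},\qquad Y^+_{i,r}(w)=\mathbf 1\big[y\le t[r,r+L)\big]-t^{(r)} .$$

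Suppose that $\nu$ has level $r$ and word $w$, that $i$ is regular, and that $v$ is as in Lemma 3. On $[i,i+r+L)$, the digits of $\langle v,\pi v\rangle$ are those of $v+g_\omega$. So $v-x_i$ equals $0^r\varepsilon$ there, with $\Lambda\varepsilon=e$. Hence $y=\langle v,\pi v\rangle[i+r,i+r+L)$, and
$$Y^-_{i,r}(w)\le\Delta_i(\nu;t)\le Y^+_{i,r}(w).\tag{2}$$
Since $e\mapsto y$ is a bijection,
$$\text{the average of }Y^\pm_{i,r}\text{ over }e\in R^L\text{ has modulus at most }q^{-L}.\tag{3}$$

## 3. Three lemmas

When working in a single field $F_\alpha$, we write $Q=|F_\alpha|$ and $\rho=1/(Q-1)\le1/15$. If $\chi$ is a nontrivial additive character and $a$ is uniform on $F_\alpha^\times$, then $\mathbb E\chi(a)=-\rho$. The *independent model* is the one in which all coefficients are independent uniform units.

**Lemma 4.** *The $\psi_j$ can be chosen so that the following holds for every $\alpha$ and every $L$-element set $S\subset\mathbb Z/K$. For all but at most $L^3$ residues $m$, a digit $d$ is determined by the components $\psi_{m+i}^{-1}(d)_\alpha$, $i\in S$.*

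*Proof.* Choose $\psi_0,\dots,\psi_{K-1}$ independently and uniformly. A given $m$ fails with probability at most $q^216^{-L}=q^2k^{-4}$. Among more than $L^3$ failing residues, we can greedily pick $L$ with disjoint sets $m+S$. So the total failure probability is $O\big(K^{2L}(q^2k^{-4})^L\big)=o(1)$. ∎

Fix such $\psi_j$. The *arcs* are the ten intervals $[mk,(m+5)k)$, $0\le m<10$.

**Lemma 5.** *There is a distribution on coefficients that is admissible with probability $1-o(1)$, and whose restriction to each arc has density $O(1)$ with respect to the independent model.*

*Proof.* We treat the fields independently, so fix one. Let $U_r=\ker(\partial_{k-1}\cdots\partial_{r+1}\nabla)$. For an arc $A$ put
$$\eta_r(A)=\sum_{0\ne v\in U_r}\rho^{|A\cap\operatorname{supp}v|}.$$
Restriction to $A$ is injective on $U_r$, and $\eta_r(A)$ depends only on the layers above $r$ on $A$.

Consider the independent model. If a nonconstant word on $A$ is the restriction of an element of $U_r$, then some layer kills a nonzero word of length at least $4k$. This has probability at most $k\rho^{4k-1}$. The sum of $\rho^{|\operatorname{supp}v|}$ over all words on $A$ is $2^{5k}$. Therefore
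$$\mathbb E\eta_r(A)\le\rho^{5k-1}+2^{5k}k\rho^{4k-1}\le8^{-k},\qquad \mathbb P\big(\eta_r(A)>2^{-k}\big)\le4^{-k}.\tag{4}$$

Now choose $K$-periodic layers in the order $r=k-1,\dots,0$. If $\eta_r(A)>2^{-k}$ for some arc, declare failure and choose the remaining periodic layers uniformly. Otherwise choose $a_r$ uniformly subject to
$$\sum_{i\bmod K}v(i)/a_r(i)=0\qquad\text{for all }v\in U_r.\tag{5}$$
Before failure, each $U_r$ consists of periodic words. Indeed, $U_{k-1}$ consists of constants, and (5) passes periodicity to $U_{r-1}=\{w:a_r\nabla w\in U_r\}$. If no failure occurs, then $V_k=a_0^{-1}U_0$ is periodic, so the coefficients are admissible.

Modulo $K$, the complement of an arc $A$ is another arc $A'$. Take a uniform periodic $a_r$ and condition on its values on $A$. By orthogonality of characters, (5) has probability $|U_r|^{-1}(1+\theta)$, where $|\theta|\le\eta_r(A')\le2^{-k}$. So (5) can be satisfied, and the joint density of all layers on $A$ is at most
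$$\big((1+2^{-k})/(1-2^{-k})\big)^k\le2.$$
By (4), failure has probability at most $20k\,4^{-k}$. ∎

**Lemma 6.** *Work over one field in the independent model, and fix a word $w$. Call $j$ free at level $r$ if $w$ does not vanish identically on $[j,j+r]$. If $S$ is a finite set of positions free at level $r$, then $\mathbb P(T_rw=0\text{ on }S)\le(2\rho)^{|S|}$.*

*Proof.* The case $r=0$ is trivial. For $r>0$, split $S$ into maximal intervals $[j,j+m)$. The word $a_{r-1}T_{r-1}w$ must be constant on each of the disjoint intervals $[j,j+m]$. Given the lower layers, it is a nonzero constant with probability at most $\rho^m$, independently for different intervals.

If the constant is zero, then $T_{r-1}w=0$ on $[j,j+m]$. In that case all these positions are free at level $r-1$. To see this, suppose one is not, and take a neighbour of it in $[j,j+m]$. The smaller of the two is free at level $r$. So the neighbour's window contains exactly one nonzero entry of $w$, at an end, and $T_{r-1}w$ is nonzero there. This is a contradiction.

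Summing over which intervals carry the constant zero, induction bounds the probability by $\prod\big(\rho^m+(2\rho)^{m+1}\big)\le\prod(2\rho)^m$. ∎

## 4. Few thresholds have large errors

For a node $\mu$, let $H(\mu;t)$ be the sum of $|\Delta(\nu;t)|$ over its children $\nu$. Thus $H\le qK$.

**Proposition 7.** *There are admissible coefficients, and sets $E_{p,r}$ of digit words of length $r$ with $|E_{p,r}|\le\exp(O(pL))$, such that for every scale $p$, row $u$ and threshold $t$,*
$$\sum_{r<k:\ t[0,r)\notin E_{p,r}}H(\nu_{r+1}(u);t)\ll L^2k^2/p .$$

*Proof.* Fix $p$ and an arc $A=[mk,(m+5)k)$, and let $I=[mk,(m+1)k)$. Work in the independent model. We will define *exceptional* thresholds at each level $r\in[p+n,k)$ and show that they have $\exp(O(pL))$ prefixes of length $r$. We will then prove that, with probability $1-O(e^{-k})$,
$$\sum_{\substack{p+n\le r<k\\ t\text{ not exceptional at }r}}\Big|\sum_{i\in I}Y^\pm_{i,r}(T_ru+c/a_r)\Big|\ll L^2k^2/p\tag{6}$$
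for all $u\in R^A$, all $t$, all $c\in R$ and both signs.

This suffices. By (G), everything involved depends only on the coefficients on $A$. So Lemma 5 gives admissible coefficients satisfying (6) for all arcs and scales. Let $E_{p,r}$ collect the exceptional prefixes from the ten arcs, and let it be empty for $r<p+n$. Now apply (1) and (2). The irregular indices and the levels below $p+n$ contribute $O(k^2/p)$.

All union bounds below are over $e^{O(k)}$ choices. So it is enough to bound each failure probability by $e^{-Ck}$, where $C$ can be made large by enlarging the implied constants.

**Step 1: exceptional thresholds.** Partition $I$ into *cells* of length $p$. Call $t$ *$s$-dependent* if, for some $\alpha$ and some cell $J=[j-p,j)$, the $\alpha$-components of the words $(T_px_i)[j,j+s)$, $i\in J$, satisfy $L$ linearly independent relations. Call $t$ *exceptional at $r$* if $t^{(h)}$ is $(r-n)$-dependent for some $0\le h\le n$.

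We count the prefixes $t[0,s)$ of $s$-dependent thresholds. Fix $\alpha$ and $J$. Put the relations $\lambda^1,\dots,\lambda^L\in F_\alpha^J$ in echelon form, so that the indices $i_l=\min\operatorname{supp}\lambda^l$ are distinct. There are at most $q^{pL}$ choices. Consider the words
$$\phi_l(j')=\sum_{i\in J}\lambda^l_i\,\psi_{j'}^{-1}(t_{j'-i})_\alpha\qquad(j\le j'<j+s+p).$$
By (G), $T_p\phi_l$ vanishes outside $[K-p,K)$. So each $\phi_l$ has at most $q^{2p}$ possibilities.

For $p\le m'<s$, the value $\phi_l(m'+i_l)$ and the digits $t[0,m')$ determine $\psi_{m'+i_l}^{-1}(t_{m'})_\alpha$. By Lemma 4, these $L$ values determine $t_{m'}$, except for at most $L^3$ indices $m'$. Hence there are $O(k\,q^{3pL+p+L^3})$ prefixes. Passing to exceptional prefixes of length $s+n$ costs a factor $(n+1)q^n$. Since $p\ge L^2$, the total is $\exp(O(pL))$.

**Step 2: long runs of zeros are rare.** Put $d_{i,s}=T_s(u-x_i)$, for $i\in I$ and $p\le s<k$. Fix a component $\alpha$. Let $z_{i,s}$ be the largest $z\le2k-s$ such that this component of $d_{i,s}$ vanishes on $[i,i+z)$. If $z_{i,s}\ge1$, then $z_{i,s+1}=z_{i,s}-1$. Call $(i,s)$ a *birth of length $z_{i,s}$* if $z_{i,s}\ge1$ and either $s=p$ or $z_{i,s-1}=0$.

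With probability $1-O(e^{-k})$, the following hold for all $u,t,\alpha$.

(a) There are $O(k)$ births of length at least $L$.

(b) There are $O(k/p)$ pairs (cell, level) containing a birth of length at least $p$.

(c) If $t$ is not $s$-dependent, then $\sum_{i\in J}z_{i,s}\ll kL$ for every cell $J$.

In (a) and (b), the level $s=p$ is within the stated bounds. For $s>p$, a birth of length at least $z$ requires $a_{s-1}d_{i,s-1}$ to be a nonzero constant on $[i,i+z]$. Given the lower layers, this has probability at most $\rho^z$ and depends only on $a_{s-1}$ on that interval.

So, within one residue class of $i$ modulo $L+1$, the probability of at least $M$ births as in (a) is at most $(k^2\rho^L)^M\le2^{-LM}$. Within the cells of one parity, the probability of at least $M$ pairs as in (b) is at most $(k^2p\rho^p)^M\le2^{-pM}$. Taking $M$ to be a large multiple of $k/L$ or $k/p$ proves (a) and (b).

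For (c), fix $t$, $s$, a cell $J=[j-p,j)$, a set $S\subset J$ and an integer $z\in[6p,2k-s]$. Take the span of the words $T_px_i$, $i\in S$, restricted to $[j,j+z+s-2p)$. It is determined by the layers below $p$. Apply $\partial_p,\dots,\partial_{s-1}$ in turn.

At layer $r$ the dimension drops by at most one, and only if the restriction of $1/a_r$ lies in the current span. The span has at most $Q^p$ elements, and the words have length at least $z-p$. So a drop has conditional probability at most $Q^p\rho^{z-p}\le\rho^{z-3p}\le2^{-z}$. The probability of at least $M$ drops is therefore at most $2^{k-Mz}$. We may thus assume that there are always $O(k/z)$ drops.

Now take $S=\{i\in J:z_{i,s}\ge z\}$. All the final words equal $(T_su)[j,j+z-p)$, so the initial span has dimension $O(k/z)$. If $t$ is not $s$-dependent, it follows that $|S|\ll k/z+L$. For $z<6p$ this bound holds as well, because $|S|\le p$ and $p^2\le k$. Summing over $z\le2k$ proves (c).

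We deduce that
$$\#\{(i,s):z_{i,s}\ge L,\ t\text{ is not }s\text{-dependent}\}\ll Lk^2/p.\tag{7}$$
Trace each such pair back to its birth, which has length at least $L$. By (a), births of length less than $p$ account for $O(kp)$ pairs. Group the other births by cell and level. For a group born in $J$ at level $s_0$, let $s_1\ge s_0$ be the first level at which $t$ is not dependent; if there is none, the group contributes nothing. The group accounts for at most $\sum_{i\in J}z_{i,s_1}\ll kL$ pairs. Now (b) gives (7).

Call $(i,r)$ *resonant* if some component of $d_{i,r-n}$ vanishes on $[i+h,i+h+L)$ for some $h\in\{L,2L,\dots,4L^2\}$. If $i+h\in I$, then from position $i+h$ onwards the word $x_i$ for $t$ equals the word $x_{i+h}$ for $t^{(h)}$. Apply (7) to these $4L$ shifts of $t$, and count the last $n$ indices of $I$ trivially. We obtain
$$\#\{(i,r)\text{ resonant}:t\text{ is not exceptional at }r\}\ll L^2k^2/p.\tag{8}$$

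**Step 3: nonresonant terms are almost centred.** Fix $u,t,c$ and a sign. Write $Y_{i,r}=Y^\pm_{i,r}(T_ru+c/a_r)$ and $s=r-n$. Resonance is determined by the layers below $s$. We claim that if $(i,r)$ is not resonant, then
$$\mathbb E(Y_{i,r}\mid\text{layers below }s)=O(k^{-4}).\tag{9}$$

The vector $e$ in the definition of $Y_{i,r}$ is
$$e=\big(M(a_sd_{i,s})+c/a_r\big)[i,i+L),\qquad M=\partial_{r-1}\cdots\partial_{s+1}\nabla .$$
Condition on all coefficients except $a_s[i,i+n)$. This fixes $M$. It also fixes $\Lambda$, because $T_s(0^r\varepsilon)$ vanishes on $[i,i+n)$.

Let $S_\alpha$ be the support of the $\alpha$-component of $d_{i,s}$ within $[i+L,i+n)$. Nonresonance gives $|S_\alpha|\ge4L$. For $\zeta\in F_\alpha^{[i,i+L)}$, the conditional expectation of $\chi(\zeta\cdot e_\alpha)$ has modulus at most $\rho^{|S_\alpha\cap\operatorname{supp}M^{\mathsf T}\zeta|}$. The components are independent. By Fourier expansion on $R^L$ and (3), the conditional mean of $Y_{i,r}$ has modulus at most
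$$q^{-L}+\prod_\alpha(1+\epsilon_\alpha)-1,\qquad\text{where }\epsilon_\alpha=\sum_{\zeta\ne0}\rho^{|S_\alpha\cap\operatorname{supp}M^{\mathsf T}\zeta|}.$$

Now average over the layers $s+1,\dots,r-1$. The word $M^{\mathsf T}\zeta$ arises from $\nabla^{\mathsf T}\zeta$ by $n-1$ steps $w\mapsto\nabla^{\mathsf T}(aw)$. After reflecting $\mathbb Z$, these are the steps in Lemma 6. The word $\nabla^{\mathsf T}\zeta$ is nonzero and supported in $[i,i+L]$, so every position in $[i+L,i+n)$ is free after these steps. Hence
$$\mathbb E\prod_{j\in S_\alpha}\big(\rho+\mathbf 1[M^{\mathsf T}\zeta(j)=0]\big)\le(3\rho)^{|S_\alpha|}.$$
Since $3\rho\le Q^{-1/2}$, we get $\mathbb E\epsilon_\alpha\le Q^L(3\rho)^{4L}\le Q^{-L}\le k^{-4}$. The $\epsilon_\alpha$ are independent, so (9) follows.

**Step 4: concentration.** Fix also a set of levels $\Gamma\subset[p+n,k)$. Split $I\times\Gamma$ into $O(n^2)$ classes according to $i\bmod2n$ and $r\bmod(n+1)$. Each class has $O(k^2/n^2)$ members. Order them by $r$ and then by $i$.

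The term $Y_{i,r}$ depends only on the layers below $r-n$ and on the layers $r-n,\dots,r$ at positions $[i,i+2n)$. Within a class these rectangles are disjoint. So, by (9), the variable $Y_{i,r}\mathbf 1[(i,r)\text{ nonresonant}]$ has conditional mean $O(k^{-4})$ given its predecessors.

By Azuma's inequality, each class sums to $O(k^{3/2}/n)$, except with probability $e^{-Ck}$. Thus the nonresonant terms sum to $O(nk^{3/2})$, simultaneously for all $u,t,c,\Gamma$ and both signs. Take $\Gamma$ to be the levels with positive nonresonant sum, and then those with negative nonresonant sum. Together with (8) and $p\le\sqrt k$, this proves (6). ∎

Fix coefficients and sets $E_{p,r}$ as in Proposition 7.

## 5. Choosing the exchanges

Ordering the children of every node orders all the rows. Let $\operatorname{Pre}(\nu)$ be the set of rows that precede the node $\nu$.

**Proposition 8.** *The children can be ordered so that $|\Delta(\operatorname{Pre}(\nu);t)|\ll L^2k^{3/2}$ for all nodes $\nu$ and thresholds $t$.*

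*Proof.* A *test* $\xi$ consists of a scale $p$, a sign, and a word $\tau\in E_{p',\ell}$ with $p'\le p$ and $\ell<k$. We regard $\tau$ as a threshold. Give the test the parameter $\lambda=\pm p/(40qk^{3/2})$ and the weight $w_\xi=e^{-CpL}$. Choose the constant $C$ so that the weights sum to at most 1. Note that $|\lambda|H\le1/4$.

Let $W(\nu;\tau)$ be the sum of $H(\mu;\tau)^2$ over the proper ancestors $\mu$ of $\nu$, and put
$$c_\xi(\nu)=w_\xi\exp\big(\lambda\Delta(\operatorname{Pre}(\nu);\tau)-16\lambda^2W(\nu;\tau)\big).$$
We choose the orders from the root down so that
$$\sum_\xi c_\xi(\nu)\,e^{\theta\lambda\Delta(\nu;\tau)}\le1\qquad(0\le\theta\le1).\tag{10}$$
This holds at the root, where $\Delta=0$. Suppose it holds at $\nu$. Order the children $\nu^1,\dots,\nu^q$ by increasing value of $\sum_\xi c_\xi(\nu)\lambda\Delta(\nu^l;\tau)$. For $0\le j\le q$ put
$$X_{\xi,j}=\sum_{l\le j}\Delta(\nu^l;\tau)-\frac jq\Delta(\nu;\tau).$$
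Then $\sum_\xi c_\xi(\nu)\lambda X_{\xi,j}\le0$ and $|X_{\xi,j}|\le H(\nu;\tau)$.

If $|x|,|y|\le h\le1/4$, then $e^{x+y-16h^2}\le e^x+y$. Indeed, $e^{x+y}\le e^x+y+4h^2$ and $e^{x+y}(1-e^{-16h^2})\ge4h^2$. Apply this with $x=\lambda(j/q)\Delta(\nu;\tau)$, $y=\lambda X_{\xi,j}$ and $h=|\lambda|H(\nu;\tau)$. By (10),
$$\sum_\xi c_\xi(\nu)\exp\Big(\lambda\sum_{l\le j}\Delta(\nu^l;\tau)-16\lambda^2H(\nu;\tau)^2\Big)\le1 .$$
This is (10) for each child at $\theta=0$ and $\theta=1$. Convexity gives the other values of $\theta$.

Using (10) with $\theta=0$ and both signs, we find for every test and every node that
$$|\Delta(\operatorname{Pre}(\nu);\tau)|\ll Lk^{3/2}+\frac p{\sqrt k}\sum_{\mu\supsetneq\nu}H(\mu;\tau).\tag{11}$$

Now fix $t$ and $\nu=\nu_{r_0}(u)$. Write $\Delta(\operatorname{Pre}(\nu);t)=\sum_{r_0\le r<k}\sigma_r(t)$, where $\sigma_r$ is the contribution of the siblings preceding $\nu_r(u)$. Let $\ell_p$ be the largest $\ell$ such that $t[0,\ell)\in E_{p',\ell}$ for some scale $p'\le p$, or $-1$ if there is none.

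The levels $r>\ell_Z$ contribute $O(L^2k^{3/2})$ by Proposition 7. The levels $r=\ell_p$ contribute $O(LK)$ in total. The remaining levels fall into bands $\ell_{p/2}<r<\ell_p$, $r\ge r_0$.

Let $[r_1,\ell_p)$ be a nonempty band, and put $\tau=t[0,\ell_p)$. All rows involved in this band lie in one node of level $\ell_p$. By Lemma 3, replacing $t$ by $\tau$ therefore changes the sum over the band by at most $K$. Nodes of level at least $\ell_p$ have $\Delta(\,\cdot\,;\tau)=0$, so the new sum equals $\Delta(\operatorname{Pre}(\nu_{r_1}(u));\tau)$.

Throughout the band we have $\tau[0,r)\notin E_{p/2,r}$. So Proposition 7 gives
$$\sum_{\mu\supsetneq\nu_{r_1}(u)}H(\mu;\tau)\ll L^2k^2/p.\tag{12}$$
For the smallest scale, (12) is trivial, since then $p<2L^2$.

It remains to sum over the $O(L)$ bands. Let $\xi_p$ be the test for the band of scale $p$, and write its sum in (12) as $h_pk^2/p$. By (11), the total is $O\big(k^{3/2}\sum_p(L+h_p)\big)$. So it suffices to show that we may also arrange
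$$\sum_ph_p\ll L^2.\tag{13}$$

We obtain (13) by sharpening the bounds for $h_p$ that the proof of Proposition 7 provides. Consider that proof at scale $p$. The nonresonant terms contribute $O(L^2k^{3/2})$. The irregular indices and the low levels contribute $O(k^2/p)$. We claim that the count (8) can be improved to
$$O(Lk^2/p).\tag{14}$$
Given this, $h_p\ll L+L^2p/\sqrt k$ for all scales but the smallest, where $h_p\ll L^2$. Since the scales are powers of two not exceeding $\sqrt k$, (13) follows.

To prove (14), consider a resonant pair $(i,r)$ with $i$ not among the last $n$ indices of $I$. Let $s=r-n$, and let $h$ be an offset witnessing the resonance. There are two cases.

*The run of zeros starting at $i+h$ has length at least $2n$.* Then it covers $[i+n,i+n+L)$. All these pairs are counted by (7) for the single shift $t^{(n)}$, which gives $O(Lk^2/p)$.

*The run has length less than $2n$.* For the shift $t^{(h)}$, we then have $L\le z_{i+h,s}<2n$. Each birth accounts for at most $2n$ such levels. By (a), the $4L$ offsets together give $O(Lnk)$ pairs, which is $O(k^2/p)$.

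This proves (14), and with it the proposition. ∎

## 6. Realizing the exchanges

We cannot simply write the rows in the order of Proposition 8, because $\Delta$ assumes that each row $u$ is followed by $\pi u$. Instead we write every row $q+2$ times. The repetitions let us realize the chosen order with a fixed multiset of junctions.

Call the nodes of level $Z$ *blocks* and those of level $2Z$ *leaves*. A block $B$ has a *first row* $f(B)$, with $m_0=\dots=m_{Z-1}=0$. This row begins with $10^{Z-1}$. The *last row* is $l(B)=\pi^{-1}f(B)$. To *write $B$* means to write the first $K$ digits of each of $f(B),\pi f(B),\dots,l(B)$.

For each $r\in[2Z,k]$ choose $\beta_r\in R^{r-Z}$. The *port* $P(\nu)$ of a node $\nu$ of level $r$ is its block with $(m_Z,\dots,m_{r-1})=\beta_r$.

**Lemma 9.** *The $\beta_r$ can be chosen so that distinct nodes have distinct ports and, for all $u$ and $t$,*
$$\sum_{r=2Z}^k|\Delta(P(\nu_r(u));t)|\ll Lk^{3/2}.$$

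*Proof.* Choose the $\beta_r$ independently and uniformly. With probability $1-o(1)$ their initial segments of length $Z$ are distinct, and then so are the ports.

Fix $u$, $t$ and a sign. The words $w_r$ of the blocks $P(\nu_r(u))$ are independent, and $w_r$ is uniform on any $r-Z$ consecutive positions. Let $X_r=\sum_{i\le K-Z-L}Y^\pm_{i,Z}(w_r)$. These indices are regular, and by (3) each term has mean $O(q^{-L})$.

Split the indices into $O(K/r)$ intervals of length at most $r/4$, and split each interval by residue modulo $L$. This gives $O(LK/r)$ classes, each with $O(r/L)$ independent terms. The inequalities of Hoeffding and Hölder give
$$\mathbb E\,e^{\lambda(X_r-\mathbb EX_r)}\le\exp\big(O(\lambda^2LK^2/r)\big)\qquad(\lambda\in\mathbb R).$$
Since $\sum_r1/r\ll L$, the sum of $X_r$ over any fixed set of levels is $O(Lk^{3/2})$, except with probability $e^{-Ck}$. Take a union bound over $u$, $t$, signs and sets of levels, and use (2). The omitted indices contribute $O(kZ)$. ∎

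### The word $\Omega_k$

Define a directed multigraph on the blocks, with three kinds of edges.

1. *Cycle edges* add 1 modulo $q^Z$ to the coordinates $(m_Z,\dots,m_{2Z-1})$. They form one cycle in each leaf.
2. *Tree edges* go from $P(\mu)$ to $P(\nu)$ and back, whenever $\nu$ is a child of $\mu$ and has level at least $2Z$.
3. *Loops* bring every in-degree and out-degree up to $q+2$.

The *tour* of a leaf starts at its port and goes once around its cycle, using all loops at each block before leaving it. The tour of a higher node treats its children in the order of Proposition 8. For each child it takes the edge down, performs the child's tour, and takes the edge back up.

The tour of the root uses every edge exactly once. Define $\Omega_k$ by writing the source block of each edge in turn. Its length is $(q+2)Kq^k$. Changing the order of siblings exchanges stretches of equal length and preserves the multiset of cyclic subwords of length $k$. This is our version of the exchange in [2].

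### Proof of Proposition 2

Fix $N$ and $t$. The first $N$ digits consist of the source blocks of an initial set of edges, which we call *used*, followed by an incomplete block. The incomplete block consists of $O(Z)$ nodes and fewer than $K$ further digits, so it contributes $O(ZK)$. The digits after $\Omega_k$ affect at most $k$ terms. Up to $O(k^{3/2})$, the error to be estimated is therefore
$$\sum_{\text{used }B\to B'}\Delta(B;t)+\sum_{a=1}^KC_a,\tag{15}$$
where
$$C_a=\sum_{\text{used }B\to B'}\mathbf 1\big[l(B)\text{ ends with }t[0,a)\big]\Big(\mathbf 1[f(B')<t^{(a)}]-\mathbf 1[f(B)<t^{(a)}]\Big).$$
Here "ends with" refers to the first $K$ digits of $l(B)$.

**The first sum.** Let $\nu$ be the lowest node that the tour has entered and not yet left. Set aside the ports of $\nu$ and of its ancestors. Among the other blocks, those that have been sources $q+2$ times are:

* the blocks in $\operatorname{Pre}(\nu)$;
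* the blocks in the finished children of $\nu$ or, if $\nu$ is a leaf, those in a cyclic interval of its blocks.

At most one further block has been a source at all. A cyclic interval is a union of $O(Z)$ nodes. So the first sum in (15) equals
$$(q+2)\Delta(\operatorname{Pre}(\nu);t)+O\Big(\sum_{\mu\supseteq\nu}|\Delta(P(\mu);t)|\Big)+O(ZK).$$
By Proposition 8 and Lemma 9, this is $O(L^2k^{3/2})$.

**The second sum.** All first rows begin with $10^{Z-1}$. So $C_a=0$ unless $t^{(a)}$ begins with this word, which happens for $O(k/Z)$ values of $a$. It remains to prove that $C_a=O(k)$.

The cycle edges and tree edges split into $O(k)$ *types*. A type has a level $r$ and two vectors $\beta,\beta'\in R^{r-Z}$. In every node of level $r$ it has one edge, from the block with $(m_Z,\dots,m_{r-1})=\beta$ to the block with $\beta'$. Tree edges are classified by level, child and direction. Cycle edges are classified by the position and value of the coordinate where the carry stops, with one more type for a complete carry.

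For a given type, $f(B)$ and $f(B')$ have fixed digit prefixes $\gamma$ and $\gamma'$ of length $r$, and $f(B')-f(B)$ is a fixed row. The last rows of its sources are exactly the rows $u$ for which $\pi u$ begins with $\gamma$.

Let $U$ be the union of the blocks whose cycle edge is used. At each level, at most two nodes meet both $U$ and its complement. By Lemma 3, every digit word $\omega$ satisfies
$$\#\{u\in U:\langle u,\pi u\rangle[K-a,\infty)\text{ begins with }\omega\}=q^{-|\omega|}|U|+O(1).\tag{16}$$
For $|\omega|>k$ this holds because the count and the main term are both at most 1.

For a type of level $r$, consider the union of the level-$r$ nodes whose edge of that type is used. It differs from $U$ only inside at most two nodes of level $r$. By Lemma 3, for $|\omega|\ge r$ the count over this union is also $q^{-|\omega|}|U|+O(1)$.

Let $\gamma''$ extend $\gamma'$. Since $f(B')-f(B)$ is fixed, requiring $f(B')$ to begin with $\gamma''$ is the same as requiring $f(B)$ to begin with a certain extension of $\gamma$ of the same length. So the number of used edges of this type for which $l(B)$ ends with $t[0,a)$ and $f(B')$ begins with $\gamma''$ is
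$$q^{-a-|\gamma''|}|U|+O(1).$$
The same holds for $f(B)$ and extensions of $\gamma$.

Write $[\gamma]$ for the cylinder of digit sequences beginning with $\gamma$. Let $G$ be the set of sequences smaller than $t^{(a)}$, and let $\mathfrak m$ be the uniform product measure. If $\gamma$ is not a prefix of $t^{(a)}$, then $G\cap[\gamma]$ is empty or equals $[\gamma]$. Otherwise it is a disjoint union of $O(k)$ cylinders. Because the degrees are bounded, $\gamma$ or $\gamma'$ is a prefix of $t^{(a)}$ for only $O(1)$ types. Hence
$$C_a=q^{-a}|U|\sum_{\text{types}}\big(\mathfrak m(G\cap[\gamma'])-\mathfrak m(G\cap[\gamma])\big)+O(k).$$

Every block has equally many incoming and outgoing non-loop edges. Therefore $\sum_{\text{types}}\mathbf 1_{[\gamma']}=\sum_{\text{types}}\mathbf 1_{[\gamma]}$, and the main term vanishes. The second sum in (15) is thus $O(k^2/Z)=O(k^{3/2})$. This proves Proposition 2, and with it Theorem 1. ∎

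## References

1. C. Aistleitner, V. Becher, A.-M. Scheerer, T. Slaman, *On the construction of absolutely normal numbers*, Acta Arith. 180 (2017).
2. C. Aistleitner, M. Hauke, A. Zafeiropoulos, *On sequences with exponentially distributed gaps*, Random Structures Algorithms 66 (2025).
3. V. Becher, O. Carton, *Normal numbers and nested perfect necklaces*, J. Complexity 54 (2019); arXiv:1805.03713.
4. R. Hofer, G. Larcher, *The exact order of discrepancy for Levin's normal number in base 2*, J. Théor. Nombres Bordeaux 35 (2023), 999–1023.
5. R. Hofer, G. Larcher, *Discrepancy bounds for normal numbers generated by necklaces in arbitrary base*, arXiv:2211.04212.
6. N. M. Korobov, *Numbers with bounded quotient and their applications to questions of Diophantine approximation*, Izv. Akad. Nauk SSSR Ser. Mat. 19 (1955), 361–380.
7. M. B. Levin, *On the discrepancy estimate of normal numbers*, Acta Arith. 88 (1999), 99–111.
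8. C. Manai, *Digit mixing under polynomial maps*, arXiv:2606.08325 (2026).
9. A. B. Owen, *Randomly permuted $(t,m,s)$-nets and $(t,s)$-sequences*, in Monte Carlo and Quasi-Monte Carlo Methods in Scientific Computing, Springer, 1995, 299–317.
10. W. M. Schmidt, *Irregularities of distribution VII*, Acta Arith. 21 (1972), 45–50.
11. J. Spencer, *Balancing games*, J. Combin. Theory Ser. B 23 (1977), 68–74.
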